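\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\kk}{\mathfrak k}
\newcommand{\supp}{\operatorname{supp}}

\title{The hyperbolic inverse problem in the ergoregion of a rotating black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a self-adjoint wave equation on a globally hyperbolic spacetime, with sources and receivers near the world line of one observer. For stationary metrics the BC-method determines the coefficients only outside the ergoregion. We prove that the determination continues wherever some Killing field is timelike. This field may change from point to point.

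As a consequence, a stationary axisymmetric black hole of Kerr type is determined up to its event horizon. The coefficients are only smooth. We assume no field equation, separation of variables, non-trapping condition or bound on the growth of waves.
\end{abstract}

\section{Introduction.}

Let $(M,g)$ be a smooth, connected, time-oriented, globally hyperbolic Lorentzian manifold without boundary, of dimension $n+1$, $n\geq 2$, and signature $(-,+,\dots,+)$. We study the equation
\begin{equation}\label{1.1}
Lu\stackrel{def}{=}\sum_{j,k=0}^n\frac1{\sqrt{|g|}}(-i\partial_j+A_j)\sqrt{|g|}\,g^{jk}(-i\partial_k+A_k)u+Vu=f,
\end{equation}
where the one-form $A$ and the function $V$ are smooth and real. For $f\in C_0^\infty(M)$ let $G^+f$ be the solution supported in the causal future of $\supp f$. The measurements in an open set $U\subset M$ are given by the operator
\begin{equation}\label{1.2}
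\Lambda f=(G^+f)|_U,\qquad f\in C_0^\infty(U).
\end{equation}
A real vector field is called a \emph{symmetry} of $L$ if its local flow preserves $g$, $A$ and $V$.

Let $L_p$, $p=1,2$, be operators of the form (\ref{1.1}) on manifolds $M_p$. Suppose that $U$ is an open subset of both manifolds, and that the metrics, time orientations and potentials coincide in $U$. Let $\kk$ be a set of pairs $K=(K_1,K_2)$, where $K_p$ is a symmetry of $L_p$ and $K_1=K_2$ in $U$. Put
\[
R_p=\{x\in M_p:\ K_p(x)\text{ is timelike for at least one }K\in\kk\}.
\]

Let $\varphi$ be a diffeomorphism of an open set $W\subset M_1$ onto an open subset of $M_2$, and let $c$ be a smooth complex function on $W$ without zeros. Write $Fv=c\,(v\circ\varphi)$ and $\sigma=|c|^{4/(n-1)}$. We call $(\varphi,c)$ an \emph{equivalence} on $W$ if $\varphi$ preserves the time orientation and
\begin{equation}\label{1.3}
\varphi^*g_2=\sigma g_1,\qquad L_1F=\sigma FL_2,\qquad K_1F=FK_2\ \ \text{for all }K\in\kk .
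\end{equation}
In terms of the potentials, with $\Box_g=\operatorname{div}_g\operatorname{grad}_g$, the second identity reads
\begin{equation}\label{1.4}
\varphi^*A_2=A_1+d\arg c,\qquad \sigma\,(V_2\circ\varphi)=V_1-|c|^{-1}\Box_{g_1}|c| .
\end{equation}
An equivalence of $M_1$ onto $M_2$ with $\varphi=I$ and $c=1$ in $U$ does not change $\Lambda$. This is the natural gauge of the problem.

A \emph{timelike homotopy} in an open set $W$ is a continuous map $(s,r)\mapsto\gamma_s(r)$ of $[0,1]^2$ into $W$ such that the $\gamma_s$ are piecewise smooth future timelike curves with the same endpoints. A set $H\subset W$ is \emph{saturated} in $W$ if $\gamma_0\subset H$ implies $\gamma_1\subset H$ for every such homotopy.

Throughout, $\Gamma$ is a smooth future timelike curve parametrized by an open interval. It is the world line of the observer. For $\Gamma\subset W$ we denote by $H(\Gamma,W)$ the smallest saturated subset of $W$ that contains $\Gamma$. This set is open (Lemma \ref{L2.4}). For example, if $g=-dt^2+h$ and $\Gamma=(-T,T)\times\{x_0\}$, then $H(\Gamma,M)=\{|t|+d_h(x,x_0)<T\}$.

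Our results are the following two theorems.

\begin{theorem}\label{T1}
Let $\Gamma\subset U\cap R_1$ and suppose that $\Lambda_1=\Lambda_2$. Then there is an equivalence $(\varphi,c)$ of $H(\Gamma,R_1)$ onto $H(\Gamma,R_2)$ such that $\varphi=I$ and $c=1$ near $\Gamma$. If $V_1$ and $V_2$ are equal to the same constant, then $|c|=1$, so that $\varphi$ is an isometry.
\end{theorem}

\begin{theorem}\label{T2}
Suppose in addition that the fields $K_1$, $K\in\kk$, are complete and commute, and that $\Gamma$ is an entire orbit of one of them. Then $H(\Gamma,R_1)$ is the connected component of $R_1$ containing $\Gamma$. In particular, if the fields $K_2$ are also complete and commuting, and $R_p=M_p$ for $p=1,2$, then $\varphi$ maps $M_1$ onto $M_2$.
\end{theorem}

The main application is to rotating black holes. Let $M=\R\times X$ and
\begin{equation}\label{1.5}
g=-N^2dt^2+h(dx-w\,dt,\,dx-w\,dt).
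\end{equation}
Here $N>0$, the Riemannian metric $h$ and the vector field $w$ do not depend on $t$, and they are invariant under a torus acting on $X$. Assume the same of $A$ and $V$. The \emph{ergoregion} is the set $|w|_h>N$, where $\partial_t$ is spacelike.

For a generator $Z$ of the torus action,
\[
g(\partial_t+Z,\partial_t+Z)=-N^2+|Z-w|_h^2 .
\]
Hence the span of $\partial_t$ and these generators gives $R=\{|w^\perp|_h<N\}$, where $w^\perp$ is the component of $w$ orthogonal to the orbits. The component along the orbits may be arbitrarily large.

The exterior regions of the Kerr, Kerr--Newman and Kerr--de Sitter black holes have the form (\ref{1.5}) with $w^\perp=0$. So $R=M$ for them, and for all their invariant deformations with $|w^\perp|_h<N$. In this class one stationary observer determines the whole exterior, including the ergoregion. No more is possible, since changes behind the horizons do not affect $\Lambda$.

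Another example is the draining vortex of acoustics, where $N=1$, $h$ is Euclidean and $w=\alpha r^{-1}\partial_r+\beta r^{-2}\partial_\phi$. Its ergoregion is $r<(\alpha^2+\beta^2)^{1/2}$, while $R=\{r>|\alpha|\}$ is the whole exterior of the horizon.

For product metrics $-dt^2+h$ the inverse problem was solved by the BC-method ([B], [BK], [KKL]). Eskin gave a localized version of that method in [E1], [E2] and applied it to stationary metrics in [E3], [E4]. There the metric is recovered outside the ergoregion. In two space dimensions, under a condition on the ergosphere, [E4] also recovers the black hole lying inside it. The method stops at the ergosphere, because the spatial part of $L$ ceases to be elliptic there. To our knowledge, smooth coefficients in an ergoregion have been recovered from linear waves only for metrics that allow separation of variables, as in [DN].

The other known uniqueness theorems do not cover a black hole exterior. In co-rotating coordinates the Kerr metric is analytic in time, but the theorem of [E5] on such metrics requires the geometric control condition, which trapped light rays violate. The results of [AFO1], [AFO2] concern the potential in a known geometry with curvature bounds. Those of [ORS1], [ORS2] require one of the metrics to be equal or close to the Minkowski metric. The results of [KLU] use a nonlinear term in the equation. For examples of non-uniqueness see [OS].

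We follow the scheme of [E2]. The coefficients are determined in a small new region, the data are transferred to that region by unique continuation, and the step is repeated. Each step uses the operators only near the place where it is made (compare Remark 4.1 in [E2]). We use this freedom to choose a new Killing field at every step. Thus no positive energy is needed on the whole spacetime, and in an ergoregion the energy of $\partial_t$ is indeed indefinite.

Locally timelike combinations of Killing fields are classical in relativity [C]. The set $H(\Gamma,W)$ is a version of the timelike envelope of Borchers and Araki, see [SW]. Since the Killing field changes, we need the local step near an arbitrary timelike curve, and we give a new proof of it.

In \S2 we collect the facts on point sources, energy and unique continuation. In \S3 we prove the local step, and in \S4 we prove Theorems \ref{T1} and \ref{T2}.

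\medskip
{\bf Remark 1.1} Both operators are assumed to have the symmetries, and these must agree in $U$. The agreement is automatic if $L_1$ has no other symmetries in $U$ and $L_2$ has the same number of independent ones, because a Killing field is determined by its restriction to an open set. We prove nothing outside $R_1$. In particular, the problem for an ergoregion with only one Killing field remains open. Unique continuation for smooth operators can fail there (c.f. [AB]).

\section{Point sources, energy and unique continuation.}

We use the notation $x\ll y$, $x\leq y$, $I^\pm$, $J^\pm$ of [O]. The relation $\ll$ is open, the relation $\leq$ is closed, and the sets $J^+(x)\cap J^-(y)$ are compact. The ends of a causal curve that is not a null geodesic are related by $\ll$. Hence each point of $\partial J^\pm(y)=J^\pm(y)\setminus I^\pm(y)$ other than $y$ is joined to $y$ by a null geodesic.

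Let $(u,v)=\int u\bar v\,d{\rm vol}_g$ and $(f,\delta_y)=f(y)$. Let $G^-$ be the advanced Green operator, and put $E=G^+-G^-$. The following facts can be found in [BGP], Chapter 3. The operators $G^\pm$ act on compactly supported distributions, and
\begin{gather*}
LG^\pm f=G^\pm Lf=f,\qquad \supp G^\pm f\subset J^\pm(\supp f),\\
(G^+f,h)=(f,G^-h),\qquad (Ef,h)=-(f,Eh).
\end{gather*}
A solution of $Lu=0$ supported in the causal future, or in the causal past, of a compact set is zero. Therefore symmetries commute with $G^\pm$.

Denote by $\mathcal C_y$ the set of nonzero covectors cotangent to the null geodesics through $y$. The \emph{exponent} of a distribution at a covector is the supremum of those $s$ for which it belongs microlocally to $H^s$ there.

\begin{lemma}\label{L2.1}
Let $\mu$ be a distribution supported at $y$. Then either $\mu=L\mu'$ with $\mu'$ supported at $y$, or there is an integer $m\geq0$ such that $WF(E\mu)=\mathcal C_y$ and the exponent of $E\mu$ is $1-\frac n2-m$ on a dense subset of $\mathcal C_y$. If $m=0$, then $E\mu$ is a nonzero multiple of $E\delta_y$. The exponent of $E\delta_y$ is $1-\frac n2$ at every point of $\mathcal C_y$.
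\end{lemma}

{\bf Proof:} Choose coordinates with $g^{00}(y)<0$. Subtracting a term $L\mu'$, we may assume that $\mu=\sum_{\alpha_0\leq1}a_\alpha\partial^\alpha\delta_y$. Suppose that $\mu\neq0$, and let $m$ be its order. Its principal symbol has the form $q(\eta)=a(\eta')+b(\eta')\eta_0$ with polynomials $a,b$.

On the null cone $\eta_0=l(\eta')\pm\sqrt{k(\eta')}$, where $l$ is linear and $k$ is a positive definite quadratic form. Since $n\geq2$, the form $k$ is not the square of a rational function. Hence $q$ does not vanish on any open part of the cone.

By [DH], \S\S6.5--6.6, $E$ is a Fourier integral operator of order $-3/2$ with nowhere vanishing principal symbol. Its canonical relation consists of the pairs of points on the same null bicharacteristic. The composition with $T_y^*M\setminus 0$ is transversal. So $E\mu$ is a Lagrangian distribution of order $m+\frac{n+1}4-\frac32$ associated with $\mathcal C_y$. On the bicharacteristic through $(y,\eta)$ its principal symbol is $q(\eta)$ times a nonzero factor. Where $q(\eta)\neq0$ the exponent is therefore
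\[
-\Big(m+\frac{n+1}4-\frac32\Big)-\frac{n+1}4=1-\frac n2-m .
\]
All the assertions follow. \qed

\medskip
We note two consequences. First, $G^-\delta_y=-E\delta_y$ outside $J^+(y)$, so
\begin{equation}\label{2.1}
\partial J^-(y)\subset\supp G^-\delta_y\subset J^-(y).
\end{equation}
Second, if $\mu$ has order at most two and $(Ef,\mu)=0$ for all $f$, then $\mu$ is a multiple of $L\delta_y$. By duality,
\begin{equation}\label{2.2}
\text{every 2-jet at $y$ satisfying $Lv(y)=0$ is the jet of some $Ef$.}
\end{equation}
In particular, the 1-jets of the functions $Ef$ at $y$ are arbitrary.

Let $K$ be a symmetry that is timelike at a point $x_*$. A smooth spacelike Cauchy surface passes through $x_*$ (see [BS]). Choose coordinates $(x^0,x')$ near $x_*$ in which $K=\partial_0$ and this surface is $x^0=0$. Let $S$ be a small open coordinate ball in the surface, centered at $x_*$, and let $\U$ be its domain of dependence. Then $\U$ is open and causally convex, and it shrinks to $x_*$ together with $S$. It is globally hyperbolic with Cauchy surface $S$, and its Green operators are the restrictions of $G^\pm$.

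We call $\U$ a \emph{$K$-cell} if $S$ is so small that Lemma \ref{L2.2} below holds and $\overline\U$ lies in a convex normal neighborhood, inside the chart, where $K$ is timelike. In a cell, $a\ll b$ if and only if the geodesic from $a$ to $b$ is future timelike. The cones $\partial J^\pm(y)\setminus\{y\}$ are smooth null hypersurfaces there, and two distinct points lie on at most one null geodesic.

In a cell the coefficients of $L$ do not depend on $x^0$. The matrix $(g^{jk})_{j,k\geq1}$ is positive definite because $\partial_0$ is timelike. Hence $L-C\partial_0^2$ is elliptic for large $C$. Elliptic regularity then gives, with local estimates,
\begin{equation}\label{2.3}
Lu=0,\quad \partial_0^ku\in H^s_{loc}\ \text{ for one $s$ and all $k$}\quad\Longrightarrow\quad u\in C^\infty .
\end{equation}
Put $\|v\|^2=\int_S\big(|v|^2+\sum_{k=0}^n|\partial_kv|^2\big)dx'$. The standard energy estimate gives $\|Ef\|\leq C_Q\|f\|_{L^2}$ for $f$ supported in a compact set $Q\subset\U$.

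\begin{lemma}\label{L2.2}
If $S$ is small enough, then for all $f,h\in C_0^\infty(\U)$
\[
|(f,Eh)|\leq C\|Ef\|\,\|Eh\|,\qquad C^{-1}\|Ef\|^2\leq|(f,KEf)|\leq C\|Ef\|^2 .
\]
\end{lemma}

{\bf Proof:} We may assume that $K$ is future-directed. Let $a^{jk}=\sqrt{|g|}g^{jk}$, $\nabla_k=\partial_k+iA_k$ and $u=Ef$. The Cauchy data of $u$ have compact support in $S$. For a smooth solution $v$ of $Lv=0$, Green's formula gives
\[
(f,v)=-\int_S\sum_{k=0}^n a^{0k}\big(\nabla_ku\,\bar v-u\,\overline{\nabla_kv}\big)dx' .
\]
This proves the first inequality. Now take $v=\partial_0u$. Use the equation to replace $\sum_k\partial_0(a^{0k}\partial_k\bar u)$ by $-\sum_{j\geq1}\sum_k\partial_j(a^{jk}\partial_k\bar u)$ and terms of lower order, and integrate by parts. The terms containing $a^{0j}$, $j\geq1$, cancel, and we obtain
\[
(f,Ku)=\int_S\Big(-a^{00}|\partial_0u|^2+\sum_{j,k=1}^n a^{jk}\partial_ju\,\overline{\partial_ku}\Big)dx'+O\big(\|u\|_{L^2(S)}\|u\|\big).
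\]
Here $a^{00}<0$, since $S$ is spacelike, so the integrand is positive definite. By the Poincar\'e inequality $\|u\|_{L^2(S)}\leq C\operatorname{diam}(S)\|u\|$. The error is therefore absorbed when $S$ is small. \qed

\medskip
We use Tataru's theorem ([T], see also [H2], [RZ]) in the following form. \emph{Suppose that the coefficients of $L$ do not depend on $x^0$ and that $(g^{jk})_{j,k\geq1}$ is positive definite. If a smooth solution of $Lu=0$ vanishes on one side of a smooth hypersurface that is non-characteristic at $z$, then $u=0$ near $z$.}

For a piecewise smooth future timelike curve $\beta:[0,1]\to M$ put
\[
D(\beta)=I^+(\beta(0))\cap I^-(\beta(1)).
\]

\begin{lemma}\label{L2.3}
Let $\beta$ lie in a cell. Then every point of $D(\beta)$ lies on a curve that is timelike homotopic to $\beta$ in the cell. If a distribution $u$ satisfies $Lu=0$ near $\overline{D(\beta)}$ and vanishes near $\beta$, then $u=0$ in $D(\beta)$.
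\end{lemma}

{\bf Proof:} Let $x\in D(\beta)$, and let $\beta'$ be the broken geodesic from $\beta(0)$ through $x$ to $\beta(1)$. Replace the arc $\beta|_{[0,s]}$ by the geodesic with the same ends, $0\le s\le1$. This deforms $\beta$ into the geodesic from $\beta(0)$ to $\beta(1)$. Treating $\beta'$ in the same way, we get a timelike homotopy $\beta_s$ from $\beta$ to $\beta'$. It lies in $\overline{D(\beta)}$, and the one-sided tangent vectors of all the $\beta_s$ belong to a compact set of future timelike vectors.

Let $u$ be smooth, and suppose that $\beta_s$ first meets $\supp u$ at $s=s_0$. For $s<s_0$ close to $s_0$, the Euclidean distance in the chart from $\beta_s$ to $\supp u$ is small and positive. It is attained at some points $\beta_s(r)$ and $z\in\supp u$. We have $0<r<1$, since $u$ vanishes near the common endpoints. The function $u$ vanishes in the ball with center $\beta_s(r)$ whose boundary passes through $z$.

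The conormal of this ball at $z$ is $\xi=z-\beta_s(r)$. By minimality, $\xi\cdot\dot\beta_s(r-0)\geq0\geq\xi\cdot\dot\beta_s(r+0)$. So $\xi$ annihilates a convex combination of these two vectors. When $s$ is close to $s_0$, this combination is timelike at $z$ as well. Thus $\xi$ is spacelike, and Tataru's theorem gives $z\notin\supp u$. This contradiction shows that $u=0$ near $x$.

If $u$ is a distribution, we convolve it in $x^0$ with a narrow mollifier. The result is a solution near $\overline{D(\beta)}$ that vanishes near $\beta$, and it is smooth by (\ref{2.3}). So it vanishes in $D(\beta)$, and we pass to the limit. \qed

\medskip
By applying the lemma to compact subarcs, we see that it is enough to have $Lu=0$ in $D(\beta)$ and $u=0$ near $\beta((0,1))$.

\begin{lemma}\label{L2.4}
Let $W\supset\Gamma$ be open. Then $H(\Gamma,W)$ is open. Suppose that $L$ is given in $W$ and that at each point of $W$ some symmetry of $L$ is timelike. If $Lu=0$ in $W$ and $u=0$ near $\Gamma$, then $u=0$ in $H(\Gamma,W)$.
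\end{lemma}

{\bf Proof:} Small deformations of a timelike curve with fixed ends sweep out a neighborhood of each of its inner points. Hence the interior of $H(\Gamma,W)$ contains $\Gamma$ and is saturated. So it equals $H(\Gamma,W)$.

It remains to show that $W\setminus\supp u$ is saturated. Suppose that a timelike homotopy starting in this set first meets $\supp u$ at $x_*=\gamma_{s_0}(r_0)$. Then $0<r_0<1$. Take a cell in $W$ around $x_*$. For small $\e$, and then for $s<s_0$ close to $s_0$, the arc $\beta=\gamma_s|_{[r_0-\e,r_0+\e]}$ lies in the cell and $x_*\in D(\beta)$. Lemma \ref{L2.3} gives $x_*\notin\supp u$, a contradiction. \qed

\section{The local step.}

Let $(\varphi,c)$ be an equivalence on an open set $\OO\subset M_1$. By (\ref{1.3}) we have $\varphi^*d{\rm vol}_{g_2}=\sigma|c|^2d{\rm vol}_{g_1}$. Therefore
\begin{equation}\label{3.1}
(\sigma Fh,Fv)=(h,v),\qquad h\in C_0^\infty(\varphi(\OO)).
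\end{equation}
We say that \emph{the Green operators agree on $\OO$} if
\begin{equation}\label{3.2}
G_1^\pm(\sigma Fh)=FG_2^\pm h\ \text{ in }\OO\quad\text{for all }h\in C_0^\infty(\varphi(\OO)).
\end{equation}
This condition is symmetric in the two operators. The aim of this section is the following lemma.

\begin{lemma}\label{L3.1}
Let $K\in\kk$, and let $\U_p$ be a $K_p$-cell in $M_p$, $p=1,2$. Let $\beta$ be a piecewise smooth future timelike curve in an open set $\OO\subset\U_1$. Let $(\varphi,c)$ be an equivalence on $\OO$ such that $\varphi(\OO)\subset\U_2$ and the Green operators agree on $\OO$. Then there is an equivalence $(\varphi',c')$ of $D_1=D(\beta)$ onto $D_2=D(\varphi\circ\beta)$ that coincides with $(\varphi,c)$ near $\beta((0,1))$.
\end{lemma}

Let $\mathcal S_p$ be the space of the restrictions to $\U_p$ of the functions $E_pf$, $f\in C_0^\infty(\U_p)$. It is invariant under all symmetries. We first transplant solutions from $\U_2$ to $D_1$. The identity (\ref{3.4}) used for this plays the role of the Blagoveshchenskii identity of the BC-method.

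\begin{lemma}\label{L3.2}
For each $v\in\mathcal S_2$ there is a unique smooth solution $Tv$ of $L_1Tv=0$ in $D_1$ that equals $Fv$ in $\OO\cap D_1$. We have $K_1'Tv=TK_2'v$ for all $K'\in\kk$. For each $x\in D_1$ the formula $(h,u_x)=(TE_2h)(x)$ defines a distribution $u_x$ in $\U_2$, and
\begin{equation}\label{3.3}
L_2u_x=0\ \text{ in }\U_2,\qquad Fu_x=-E_1\delta_x\ \text{ in }\OO .
\end{equation}
\end{lemma}

{\bf Proof:} Let $h\in C_0^\infty(\varphi(\OO))$ and $f=\sigma Fh$. By (\ref{3.2}), (\ref{1.3}) and (\ref{3.1}),
\begin{equation}\label{3.4}
(f,K_1E_1f)=(f,FK_2E_2h)=(h,K_2E_2h).
\end{equation}
Lemma \ref{L2.2}, applied in both cells, gives $\|E_2h\|\leq C\|E_1f\|$ and
\[
|(f,Fv)|=|(h,v)|\leq C\|v\|\,\|E_1f\|,\qquad f\in C_0^\infty(\OO).
\]
By the Hahn--Banach theorem, $E_1f\mapsto(f,Fv)$ extends to a linear functional $\ell$ on $\mathcal S_1$ with the same bound. Define $w$ by $(f,w)=\ell(E_1f)$ for all $f\in C_0^\infty(\U_1)$. Then $w=Fv$ in $\OO$, and $L_1w=0$ because $E_1L_1f=0$. By the energy estimate, $\|w\|_{L^2(Q)}\leq C_Q\|v\|$ for compact $Q\subset\U_1$.

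Put $Tv=w|_{D_1}$. By Lemma \ref{L2.3}, a solution in $D_1$ is determined by its values in $\OO\cap D_1$. This gives the uniqueness and linearity of $T$, and also the identity $K_1'Tv=TK_2'v$. In particular $K_1^kTv=TK_2^kv\in L^2_{loc}$ for all $k$. By (\ref{2.3}), $Tv$ is smooth and, for some $k_0$,
\[
|Tv(x)|\leq C_x\sum_{k\leq k_0}\|K_2^kv\| .
\]
Since $K_2^kE_2h=E_2K_2^kh$, it follows that $u_x$ is a distribution. We have $L_2u_x=0$ because $E_2L_2h=0$.

Finally, let $h\in C_0^\infty(\varphi(\OO))$. By (\ref{3.2}) and uniqueness,
\begin{equation}\label{3.5}
TE_2h=E_1(\sigma Fh)\quad\text{in }D_1 .
\end{equation}
Hence $(\sigma Fh,Fu_x)=(h,u_x)=-(\sigma Fh,E_1\delta_x)$, which is the second relation in (\ref{3.3}). \qed

\medskip
Next we show that $T$ acts pointwise.

\begin{lemma}\label{L3.3}
For each $x\in D_1$ there are $y\in D_2$ and $\kappa\neq0$ such that $Tv(x)=\kappa\,v(y)$ for all $v\in\mathcal S_2$.
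\end{lemma}

{\bf Proof:} If $x$ lies on $\beta$, take $y=\varphi(x)$ and $\kappa=c(x)$. Otherwise put
\[
s_-=\max\{s:\beta(s)\leq x\},\qquad s_+=\min\{s:x\leq\beta(s)\}.
\]
Then $0<s_-<s_+<1$. The points $a=\beta(s_-)$ and $b=\beta(s_+)$ lie on the past and future light cones of $x$. Let $a'=\varphi(a)$ and $b'=\varphi(b)$, so that $a'\ll b'$. All sets in $M_2$ are now taken inside $\U_2$.

\smallskip
\emph{Step 1. The support of $u_x$.} The open arc of $\beta$ between $a$ and $b$ avoids $J^+(x)\cup J^-(x)$. By (\ref{3.3}), $u_x$ vanishes near the image of this arc. By Lemma \ref{L2.3}, $u_x=0$ in $I^+(a')\cap I^-(b')$.

Now let $y\notin J^+(a')\cup J^-(b')$. Put $\beta_\e=\beta|_{[s_--\e,s_++\e]}$. If $\e$ is small and $h$ is supported close enough to $y$, then $E_2h$ vanishes near $\varphi\circ\beta_\e$. So $TE_2h$ vanishes near $\beta_\e$, and hence in $D(\beta_\e)$, which contains $x$. Thus $u_x=0$ near $y$.

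We conclude that $\supp u_x\subset Z^+\cup Z^-$, where
\[
Z^+=J^+(a')\setminus I^-(b'),\qquad Z^-=J^-(b')\setminus I^+(a').
\]
These two closed sets intersect in $\Sigma=\partial J^+(a')\cap\partial J^-(b')\subset D_2$.

\smallskip
\emph{Step 2. The set $Y=\Sigma\cap\supp u_x$ has at most two points.} A null geodesic through $b'$ meets $\Sigma$ at most once. Indeed, suppose that it contains two points $y\leq y'$ of $\Sigma$. Since $y'\notin I^+(a')$, the path from $a'$ through $y$ to $y'$ is an unbroken null geodesic. Then $a'$ and $b'$ lie on one null geodesic, which is impossible in a cell because $a'\ll b'$. In the same way, a null geodesic through $a'$ meets $\Sigma$ at most once.

Let $\eta^+$ be the null geodesic through $b'$ whose direction is the image under $d\varphi$ of the direction of the geodesic from $x$ to $b$. Define $\eta^-$ through $a'$ similarly. Let $y\in\Sigma$ lie on neither of them. Then the hypersurfaces $\partial J^+(y)$ and $\varphi(\partial J^+(x)\cap\OO)$ cross transversally at $b'$, and the past cones cross transversally at $a'$. Hence there are points $\tilde a$, $\tilde b$, arbitrarily close to $a$, $b$, with
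\[
\tilde a\notin J^-(x),\qquad \tilde b\notin J^+(x),\qquad \varphi(\tilde a)\ll y\ll\varphi(\tilde b).
\]
A small deformation of $\beta|_{[s_-,s_+]}$ is a timelike curve in $\OO$ from $\tilde a$ to $\tilde b$. It avoids $J^+(x)$ because $\tilde b$ does, and it avoids $J^-(x)$ because $\tilde a$ does. So $u_x$ vanishes near its image, and by Lemma \ref{L2.3} also near $y$. Therefore $Y\subset\eta^+\cup\eta^-$, and $Y$ has at most two points.

\smallskip
\emph{Step 3. We have $u_x=E_2\mu$ with $\mu$ supported in $Y$.} Near a point $y\in Y$ let $\theta^-$ and $\theta^+$ be defining functions of $\partial J^+(a')$ and $\partial J^-(b')$, both increasing to the future. Near $y$,
\[
Z^+=\{\theta^-\geq0,\ \theta^+\geq0\},\qquad Z^-=\{\theta^-\leq0,\ \theta^+\leq0\}.
\]
The covectors $d\theta^\pm(y)$ are null. They are not parallel, since the path from $a'$ through $y$ to $b'$ is broken. So $\theta=\theta^++\theta^-$ has timelike differential near $y$. Also $\pm\theta>0$ on $Z^\pm\setminus\Sigma$. As $WF(u_x)$ consists of null covectors, the product ${\bf 1}_{\{\theta>0\}}u_x$ is defined near $y$ ([H1], Theorem 8.2.10).

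Define $u^+$ to be this product near the points of $Y$, to be $u_x$ outside $Z^-$, and to be zero outside $Z^+$ and near $\Sigma\setminus Y$. These definitions agree on overlaps. The distribution $\mu=L_2u^+$ is supported in $Y$. Since $\supp u^+\subset J^+(a')$, we have $u^+=G_2^+\mu$. Since $\supp(u^+-u_x)\subset J^-(b')$, we have $u^+-u_x=G_2^-\mu$. Thus $u_x=E_2\mu$.

\smallskip
\emph{Step 4. Comparison of singularities.} Write $\mu=\sum_{y\in Y}\mu_y$ with $\mu_y$ supported at $y$. Suppose that $E_2\mu_y\neq0$. By Lemma \ref{L2.1}, its wave front set contains the covectors at $b'$ cotangent to the geodesic from $y$ to $b'$. This geodesic contains no other point of $\Sigma$, so these covectors belong to $WF(u_x)$. By (\ref{3.3}), the only covectors at $b'$ in $WF(u_x)$ are those cotangent to $\eta^+$. Hence $y\in\eta^+$, and there is at most one such $y$.

Since $u_x\neq0$ by (\ref{3.3}), we get $u_x=E_2\mu_y$ for a single point $y$. By (\ref{3.3}) again, the exponent of $u_x$ is $1-\frac n2$ at all points of its wave front set near $b'$. So $m=0$ in Lemma \ref{L2.1}, and $u_x=-\bar\kappa E_2\delta_y$ with $\kappa\neq0$. This means that $(TE_2h)(x)=\kappa\,(E_2h)(y)$ for all $h$. \qed

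\medskip
{\bf Proof of Lemma \ref{L3.1}:} For distinct $y\in\U_2$ the sets $\mathcal C_y$ are distinct. So the functionals $v\mapsto v(y)$ on $\mathcal S_2$ are nonzero and pairwise non-proportional. Hence $y=\varphi'(x)$ and $\kappa=c'(x)$ are uniquely defined by Lemma \ref{L3.3}. They coincide with $\varphi(x)$ and $c(x)$ in $\OO\cap D_1$. With $F'v=c'\,(v\circ\varphi')$ we have
\begin{equation}\label{3.6}
Tv=F'v,\qquad v\in\mathcal S_2 .
\end{equation}

Let $x_k\to x$ in $D_1$. Along a subsequence, $\varphi'(x_k)$ tends to a point $y'$ of the compact set $\overline{D_2}\subset\U_2$. Taking $v$ with $v(y')\neq0$ in (\ref{3.6}), we see that $c'(x_k)$ has a finite limit $\kappa'$. Then $\kappa'v(y')=c'(x)v(\varphi'(x))$ for all $v$, so $y'=\varphi'(x)$ and $\kappa'=c'(x)$. Thus $\varphi'$ and $c'$ are continuous.

By (\ref{2.2}) we can choose $v_0,\dots,v_{n+1}\in\mathcal S_2$ such that $v_0\neq0$ near $\varphi'(x)$ and the functions $\operatorname{Re}(v_j/v_0)$, $1\leq j\leq n+1$, are coordinates there. Their compositions with $\varphi'$ are the smooth functions $\operatorname{Re}(Tv_j/Tv_0)$. Hence $\varphi'$ is smooth, and so is $c'=Tv_0/(v_0\circ\varphi')$.

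Interchanging the two operators, we get a smooth map $\psi:D_2\to D_1$. Let $x\in D_1$ and $x'=\psi(\varphi'(x))$. By (\ref{3.5}), (\ref{3.6}) and their counterparts for $\psi$, there is $\kappa''\neq0$ such that $E_1f(x)=\kappa''E_1f(x')$ for all $f\in C_0^\infty(\OO)$. So $E_1\delta_x$ and $E_1\delta_{x'}$ are proportional in $\OO$, and by Lemma \ref{L2.3} in $D_1$. Comparing their wave front sets over $x$ gives $x'=x$. Likewise $\varphi'\circ\psi=I$. Thus $\varphi'$ is a diffeomorphism of $D_1$ onto $D_2$.

It remains to check (\ref{1.3}). On $\mathcal S_2$ we have $L_1F'=0$ and $K_1'F'=F'K_2'$ for all $K'\in\kk$. By (\ref{2.2}), the second identity holds for all functions, and $L_1F'=\lambda F'L_2$ with a smooth function $\lambda$. The principal symbols give $\varphi'^*g_2=\lambda g_1$. The set $D_1$ is connected, since each of its points is joined in $D_1$ by a timelike curve to a point of $\beta$ near $\beta(0)$. Hence $\lambda>0$, and $\varphi'$ preserves the time orientation.

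The operator $F'L_2F'^{-1}=\lambda^{-1}L_1$ is symmetric with respect to both of the measures $\lambda\,d{\rm vol}_{g_1}$ and
\[
|c'|^{-2}\varphi'^*d{\rm vol}_{g_2}=|c'|^{-2}\lambda^{(n+1)/2}d{\rm vol}_{g_1}.
\]
So it commutes with multiplication by their ratio $|c'|^{-2}\lambda^{(n-1)/2}$. The ratio is therefore constant, and it equals one near $\beta$. Thus $\lambda=|c'|^{4/(n-1)}$. \qed

\section{The global step.}

We begin with a lemma that makes the local maps fit together. Its geometric part is the observation of [KLU] that a point is determined by the trace of its light cone. Put
\[
\DD=I^+(\Gamma)\cap I^-(\Gamma).
\]
This is an open set containing $\Gamma$, and $J^+(a)\cap J^-(b)\subset\DD$ whenever $a,b\in\DD$.

\begin{lemma}\label{L4.1}
Let $U'$ be an open neighborhood of $\Gamma$. The functionals $f\mapsto(G^+f)(y)$ on $C_0^\infty(U')$, $y\in\DD$, are nonzero and pairwise non-proportional.
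\end{lemma}

{\bf Proof:} The functional is given by the restriction of $G^-\delta_y$ to $U'$. Let $y,y'\in\DD$. Around a long enough arc of $\Gamma$ choose an open tube $B\subset U'$, foliated by timelike curves that start in $I^-(y)\cap I^-(y')$ and end in $I^+(y)\cap I^+(y')$. By (\ref{2.1}), the last point of $J^-(y)$ on each of these curves is also the last point of $\supp G^-\delta_y$. So the functional is nonzero.

Suppose that the functionals of $y$ and $y'$ are proportional. Then $J^-(y)\cap B=J^-(y')\cap B$. The common boundary $P$ of these sets in $B$ meets every curve of the foliation.

Take $z\in P$ different from $y$ and $y'$. Let $\eta$ be a null geodesic from $z$ to $y$. It lies in $\partial J^-(y)$. A point $z'$ of $\eta$ slightly later than $z$ belongs to $P$, so a null geodesic joins $z'$ to $y'$. That geodesic must continue $\eta$ without a break, since $z\notin I^-(y')$. Hence $y$ and $y'$ lie on the maximal extension of $\eta$.

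Suppose that $y\neq y'$, say $y\leq y'$. Since $n\geq2$, one geodesic cannot meet all the curves of the foliation. So some point $z''\in P$ is not on the extension of $\eta$. It is joined to $y'$ by a null geodesic broken at $y$, and therefore $z''\in I^-(y')$. This contradicts $z''\in P$. \qed

\medskip
Now assume the hypotheses of Theorem \ref{T1}. Let $\DD_p$ be the set $\DD$ in $M_p$, and put $U_0=U\cap R_1\cap\DD_1\cap\DD_2$. The curve $\Gamma$ is closed in $\DD_p$, because for $a,b\in\Gamma$ the set $J^+(a)\cap J^-(b)$ meets $\Gamma$ in a compact arc. So we can fix an open set $U'\subset U_0$ containing $\Gamma$ whose closures in $\DD_1$ and in $\DD_2$ both lie in $U_0$.

Let $X$ be the set of all $x\in\DD_1$ for which there are $y\in\DD_2$ and $\kappa\neq0$ such that
\begin{equation}\label{4.1}
(G_1^+f)(x)=\kappa\,(G_2^+f)(y)\quad\text{for all }f\in C_0^\infty(U').
\end{equation}
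By Lemma \ref{L4.1}, $y=\varphi(x)$ and $\kappa=c(x)$ are unique, and $\varphi$ is injective on $X$. Since $\Lambda_1=\Lambda_2$, we have $U_0\subset X$, with $\varphi=I$ and $c=1$ there.

\begin{lemma}\label{L4.2}
Let $x_k\in X$ tend to $x\in\DD_1$, and let the points $\varphi(x_k)$ stay in a compact subset of $\DD_2$. Then $x\in X$, $\varphi(x_k)\to\varphi(x)$ and $c(x_k)\to c(x)$.
\end{lemma}

{\bf Proof:} Every subsequence has a further subsequence along which $\varphi(x_k)$ tends to some $y\in\DD_2$. The functional of $y$ is nonzero, so (\ref{4.1}) shows that $c(x_k)$ has a finite limit $\kappa$. Then (\ref{4.1}) holds for $x$, $y$ and $\kappa$. The functional of $x$ is nonzero, so $\kappa\neq0$. The uniqueness of $y$ and $\kappa$ completes the proof. \qed

\medskip
Let $\Omega$ be the union of all open sets contained in $X\cap R_1$ on which $(\varphi,c)$ is an equivalence. Then $U_0\subset\Omega$. Since $\varphi$ is injective, $(\varphi,c)$ is an equivalence on $\Omega$. Put $H=H(\Gamma,\Omega)$. The next lemma transfers the data to $H$. It corresponds to Lemma 2.4 of [E2].

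\begin{lemma}\label{L4.3}
The Green operators agree on $H$.
\end{lemma}

{\bf Proof:} Let $h\in C_0^\infty(\varphi(\Omega))$ and $w=G_1^-(\sigma Fh)-FG_2^-h$. By (\ref{1.3}), $L_1w=0$ in $\Omega$. For $f\in C_0^\infty(U')$, (\ref{4.1}) and (\ref{3.1}) give
\[
(G_1^-(\sigma Fh),f)=(\sigma Fh,G_1^+f)=(\sigma Fh,FG_2^+f)=(h,G_2^+f)=(G_2^-h,f).
\]
So $w=0$ in $U'$, and by Lemma \ref{L2.4}, $w=0$ in $H$. This is (\ref{3.2}) for $G^-$. Taking adjoints and using (\ref{3.1}) gives it for $G^+$. \qed

\medskip
{\bf Proof of Theorem \ref{T1}:} We claim that $H$ is saturated in $R_1$. Let $\gamma_s$ be a timelike homotopy in $R_1$ with $\gamma_0\subset H$, and let $a,b$ be the common endpoints. All the curves lie in $J^+(a)\cap J^-(b)\subset\DD_1$. It is enough to show that they lie in $\Omega$.

Suppose that they do not. Let $s_0>0$ be the first value for which $\gamma_{s_0}\not\subset\Omega$, and take $x_*=\gamma_{s_0}(r_0)\notin\Omega$. Then $0<r_0<1$, and $\gamma_s\subset H$ for $s<s_0$.

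For $s<s_0$ the curve $\varphi\circ\gamma_s$ is timelike and joins $\varphi(a)$ to $\varphi(b)$. So it lies in the compact set $J^+(\varphi(a))\cap J^-(\varphi(b))\subset\DD_2$. By Lemma \ref{L4.2}, $\gamma_{s_0}\subset X$, and $\varphi$ and $c$ are continuous on $\bigcup_{s\leq s_0}\gamma_s$. Put $y_*=\varphi(x_*)$.

Choose $K\in\kk$ such that $K_1$ is timelike at $x_*$. In $\Omega$ we have
\[
g_2(K_2,K_2)\circ\varphi=|c|^{4/(n-1)}g_1(K_1,K_1).
\]
By continuity this holds at $x_*$ too. Since $c(x_*)\neq0$, the field $K_2$ is timelike at $y_*$.

We have $x_*\notin U_0$. Also $y_*\notin U_0$, because $\varphi$ is injective and equals the identity on $U_0$. Therefore we can choose a $K_1$-cell $\U_1\subset\DD_1$ around $x_*$ and a $K_2$-cell $\U_2\subset\DD_2$ around $y_*$, both disjoint from $U'$.

For small $\e$, and then for $s<s_0$ close to $s_0$, the arc $\beta=\gamma_s|_{[r_0-\e,r_0+\e]}$ satisfies
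\[
\beta\subset\U_1,\qquad \varphi\circ\beta\subset\U_2,\qquad x_*\in D(\beta).
\]
By Lemma \ref{L4.3}, we can apply Lemma \ref{L3.1} with $\OO=H\cap\U_1\cap\varphi^{-1}(\U_2)$. We obtain an equivalence $(\varphi',c')$ on $D(\beta)$.

Let $f\in C_0^\infty(U')$. Since $f$ vanishes in both cells, the function
\[
G_1^+f-c'\,(G_2^+f)\circ\varphi'
\]
is annihilated by $L_1$ in $D(\beta)$. By (\ref{4.1}) it vanishes near the inner points of $\beta$. By Lemma \ref{L2.3} it vanishes in $D(\beta)$. Hence $D(\beta)\subset X$ and $(\varphi,c)=(\varphi',c')$ there. As $D(\beta)\subset\U_1\subset R_1$, we get $x_*\in\Omega$. This contradiction proves the claim.

It follows that $H(\Gamma,R_1)=H(\Gamma,\Omega)$. An equivalence preserves the causal character of each $K$. So when the two operators are interchanged, the same construction gives the map $\varphi^{-1}$ and the set $\varphi(\Omega)$. Hence $H(\Gamma,R_2)=H(\Gamma,\varphi(\Omega))$. Since $\varphi$ and $\varphi^{-1}$ carry timelike homotopies to timelike homotopies, $\varphi$ maps $H(\Gamma,R_1)$ onto $H(\Gamma,R_2)$.

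Finally, let $V_1=V_2=V_0$ be a constant, and put $\rho=|c|$. By (\ref{1.4}),
\[
(-\Box_{g_1}+V')(\rho-1)=0\ \text{ in }H,\qquad V'=V_0\,\frac{\rho-\rho^{(n+3)/(n-1)}}{\rho-1}.
\]
Here $V'$ is a smooth function of $\rho>0$. Applying $K_1F=FK_2$ to the function $1$ gives $K_1c=0$. So every $K_1$ is a symmetry of $-\Box_{g_1}+V'$. Since $H$ is saturated in $R_1$, we have $H(\Gamma,H)=H$. As $\rho=1$ near $\Gamma$, Lemma \ref{L2.4} gives $\rho=1$ in $H$. \qed

\medskip
{\bf Proof of Theorem \ref{T2}:} We drop the index $1$ and write $H=H(\Gamma,R)$. The fields of $\kk$ commute, so their flows preserve $R$. Hence they carry saturated sets to saturated sets.

Suppose that the flow of $K\in\kk$ preserves $H$, and that $K$ is timelike at a point $x\in\overline H$. We claim that $x\in H$. Take a $K$-cell around $x$. If $x'\in H$ is close to $x$, then the orbit of $K$ through $x'$ has an arc $\beta\subset H$ in the cell with $x\in D(\beta)$. The first assertion of Lemma \ref{L2.3} gives $x\in H$.

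Let $\Gamma$ be an orbit of $K^0\in\kk$, and let $R^0$ be the component of $\{g(K^0,K^0)<0\}$ containing $\Gamma$. The flow of $K^0$ preserves $\Gamma$, and hence $H$. By the claim, $H\cap R^0$ is open and closed in $R^0$, so $R^0\subset H$. Thus $H$ is the smallest saturated set containing $R^0$.

All the flows preserve $g(K^0,K^0)$ and are isotopic to the identity. So they preserve $R^0$, and therefore $H$. By the claim, $H$ is open and closed in $R$. The component of $R$ containing $\Gamma$ is saturated, so it equals $H$. The last assertion of the theorem follows by applying this to both operators and using Theorem \ref{T1}. \qed

\medskip
{\bf Remark 4.1} The union of the sets $H(\Gamma',R_1)$ over all bounded open arcs $\Gamma'$ of $\Gamma$ is open and saturated, so it equals $H(\Gamma,R_1)$. Hence each compact part of the exterior of a black hole as in \S1 is determined by measurements made during a finite time. Long-time behavior of waves plays no role, so superradiant instabilities are allowed.

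\end{document}
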